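# Existence of distorted vacuum black holes in the canonical ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider static vacuum black holes in a cavity whose wall carries a constant local temperature $T$ and an arbitrary smooth metric of positive Gauss curvature $K$. We assume neither symmetry nor closeness to a known solution. We prove that (i) every value between zero and the area of the wall is the horizon area of such a black hole, (ii) there is a lowest temperature, which is at least $\sqrt{27K_{\min}}/8\pi$, with equality only for a round wall, (iii) above a threshold temperature there are at least two black holes. As $T\to\infty$, one of them shrinks, while the other fills the cavity and has lower free energy than hot flat space. The main tool is an a priori bound on the extrinsic curvature of the wall.

## I. INTRODUCTION

The canonical ensemble of a black hole is defined by a wall, on which one prescribes the metric and the temperature. York [1] solved the resulting boundary problem in spherical symmetry. A wall of radius $R$ contains no Schwarzschild black hole if $T<\sqrt{27}/8\pi R$, and contains two if $T$ is above this value. The larger one dominates at high temperature.

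Zaslavskii [2] argued, using Israel's coordinates [3], that these features survive for walls without symmetry. His argument treats the temperature as a function of the horizon area $A_H$, which runs from zero to the wall area $A_B$. It therefore presupposes a family of solutions covering this interval, and it gives no value for the minimum temperature.

The existence of such a family is the main difficulty. The distorted black holes of Geroch and Hartle [4] are axisymmetric and are not adapted to a given wall. Studies of the Dirichlet problem for black holes, such as [5, 6], rely on symmetry or on perturbation theory. In general this problem is not elliptic [7], although convexity of the boundary improves its linearization [8]. Degree theory [9] and perturbative existence theorems [10] for static metrics concern the different data of Bartnik, in which the mean curvature is prescribed. We know of no global existence theorem for a black hole in a non-round isothermal cavity.

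In this paper we prove one. It is a black hole counterpart of the solution of Weyl's embedding problem [11], which supplies hot flat space for the same walls. Solutions are defined in Sec. II, and we write $\theta=A_H/A_B$.

**Theorem.** *Let the wall be a two-sphere with any smooth metric of Gauss curvature $K>0$.*

*(a) For every $\theta\in(0,1)$ the cavity contains a static vacuum black hole with $A_H=\theta A_B$. For any $0<\theta_1<\theta_2<1$ there is a compact connected set of solutions on which $\theta$ takes all values in $[\theta_1,\theta_2]$.*

*(b) Solutions with bounded $T$ form a compact set. Along a sequence of solutions, $T\to\infty$ if and only if $\theta(1-\theta)\to0$. The lowest temperature $T_m$ is attained, and $T_m\ge\sqrt{27K_{\min}}/8\pi$, with equality only for a round wall.*

*(c) There is a finite $T_1$, equal to York's value for a round wall, such that every $T>T_1$ is the temperature of at least two black holes with different horizon areas. They can be chosen so that, as $T\to\infty$, one has $A_H\to0$ and the other has $A_H\to A_B$ and Euclidean action $I\to-A_B/4$.*

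## II. BASIC EQUATIONS

We use the Euclidean metric

$$\hat g=V^2d\tau^2+g,\qquad \tau\sim\tau+2\pi .\tag{1}$$

A *solution* is a smooth Ricci-flat metric on $X=D^2\times S^2$, invariant under the action of $O(2)$ on the disc, and hence of the form (1). On the wall $\Sigma$ we require that $g$ induce the given metric $\gamma$, that $V$ equal some constant $V_B$, and that the outward mean curvature $H$ be positive. Solutions are identified if they differ by an equivariant diffeomorphism that fixes $\partial X$ pointwise. Convergence means smooth convergence up to such diffeomorphisms.

On the slice $M=[0,1]\times S^2$,

$$V\,\mathrm{Ric}=\nabla^2V,\qquad \Delta V=0 .\tag{2}$$

Put $W=|\nabla V|$ and $w=\sqrt W$. The horizon $V=0$ is totally geodesic, and smoothness of $\hat g$ gives $W=1$ there. On $\Sigma$, $W>0$ by Hopf's lemma. The temperature is determined by the length of the boundary circle and the horizon area by the flux of $V$:

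$$\beta=T^{-1}=2\pi V_B,\qquad A_H=\int_\Sigma W .\tag{3}$$

The reflection $\tau\to-\tau$ fixes the double $Y$ of $M$, on which $V$ extends as a smooth odd function.

For $U=\ln(V/V_B)$ and $\tilde g=e^{2U}g$, Eqs. (2) become

$$\widetilde{\mathrm{Ric}}=2\,dU\otimes dU,\qquad \tilde\Delta U=0 .\tag{4}$$

Let $\nu$ be the outward normal of $\Sigma$, let $k$ be its second fundamental form in $g$, and put $p=\partial_\nu U=W/V_B$. In $\tilde g$ the second fundamental form is $B=k+p\gamma$, with trace $h=H+2p$. The Codazzi and Gauss equations read

$$\nabla_aB_{bc}=\nabla_bB_{ac},\qquad \det B=F:=K+p^2 .\tag{5}$$

Thus $B$ is definite, and the condition $H>0$ only selects the sign $B>0$. Indeed, $B>0$ implies

$$H\ge2\left(\sqrt{K+p^2}-p\right)>0 .\tag{6}$$

Let $H_0$ be the mean curvature of the embedding of $\gamma$ in $\mathbb R^3$. By the Shi–Tam theorem [12], a boundary component of a compact three-manifold with nonnegative scalar curvature satisfies $\int H\le\int H_0$, provided $K,H>0$ on the boundary. The inequality is strict if the boundary is disconnected. Applied to $Y$, it gives

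$$E:=\frac1{8\pi}\int_\Sigma(H_0-H)>0 .\tag{7}$$

Finally, let $L=V\,\mathrm{div}(V^{-1}\nabla\,\cdot\,)$. Eqs. (2) and Bochner's formula give $LV^2=0$ and $LW^2=2|\nabla^2V|^2$. Where $W>0$, this yields a form of the identities of Israel and Robinson [3, 13]:

$$Lw=\tfrac12W^{-3/2}\left(W^2|k^\circ|^2+\tfrac12|\nabla^{\top}W|^2\right)\ge0 .\tag{8}$$

Here $k^\circ$ is the trace-free second fundamental form of the equipotential surface and $\nabla^\top$ is the gradient along it. We do not assume that $V$ is free of critical points.

Below, $\gamma$ may vary in a $C^\infty$-compact family of metrics with $K>0$. The positive constants $c,C$ depend only on this family and, in Sec. III B, on an upper bound for $T$.

## III. PROPERTIES OF THE CANONICAL ENSEMBLE

### A. Temperature and horizon area

**Statement 1.** *Every solution has $W\le1$, with $W<1$ on $\Sigma$, so that $0<\theta<1$. Also,*

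$$\int_\Sigma Hw\le4\pi V_B .\tag{9}$$

*At a point of $\Sigma$ where $w|_\Sigma$ takes its maximum $w_*$,*

$$HV_B\le4w_*(1-w_*).\tag{10}$$

*This inequality is strict unless the solution is Schwarzschild with a spherical wall. Consequently $T\ge\sqrt{27K_{\min}}/8\pi$, with equality only for Schwarzschild with the wall at its photon sphere.*

*Proof.* On $\Sigma$ we have $\partial_\nu w=-Hw/2<0$. By (8) and the maximum principle, $w\le1$ in $M$ and $w_*<1$.

At distance $r$ from the horizon, Eqs. (2) give $V=r+O(r^3)$ and $w=1-K_Hr^2/4+O(r^3)$, where $K_H$ is the Gauss curvature of the horizon. By the computation leading to (8), the field $V^{-1}\nabla(W^2+\epsilon)^{1/4}$ has nonnegative divergence, also where $W=0$. Integrating, letting $\epsilon\to0$ and using $\int K_H=4\pi$, we obtain (9).

Let $u=w+aV^2$ with $a=(1-w_*)/V_B^2$. Then $u\le1$ on $\partial M$ and at the zeros of $W$, while $Lu\ge0$ elsewhere. Hence $u\le1$ in $M$. On the wall,

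$$\partial_\nu u=-\tfrac12Hw+2aV_Bw^2 .\tag{11}$$

This is nonnegative where $w=w_*$, which is (10). By Hopf's lemma it is positive unless $u\equiv1$.

If $u\equiv1$, then $W=(1-aV^2)^2>0$ and $K_H=4a$, and the equipotentials are umbilic by (8). Their area element is proportional to $1/W$. This is the Schwarzschild metric with horizon radius $r_H=1/(2\sqrt a)$.

By (5), $K\le H^2/4+Hp$. With (10), this gives

$$K_{\min}V_B^2\le4w_*^2(1-w_*)\le\tfrac{16}{27}.$$

Equality requires Schwarzschild with $w_*=r_H/R=2/3$. ∎

**Statement 2.** *If $T\to\infty$ along a sequence of solutions, then $\theta(1-\theta)\to0$.*

*Proof.* We have $V_B\to0$. By (7) and (3), $\int H\le C$ and $\int h\le C/V_B$. The eigenvalues $\lambda_1,\lambda_2$ of $B$ satisfy

$$(\sqrt{\lambda_1}-\sqrt{\lambda_2})^2=h-2\sqrt F\le H,$$

so $(\lambda_1-\lambda_2)^2\le2Hh$. The trace-free part of $B$ therefore obeys $\int|B^\circ|\le CV_B^{-1/2}$.

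The Codazzi equation gives $dh=2\,\mathrm{div}B^\circ$. Thus $h$ minus its mean equals $2\Delta^{-1}\mathrm{div}\,\mathrm{div}B^\circ$. This operator has order zero, so it is of weak type $(1,1)$ by Calderón–Zygmund theory. Hence $V_Bh$ minus its mean tends to zero in measure. Since $V_Bh=2W+V_BH$, it follows that $W-\theta\to0$ in measure.

Suppose that $\theta\to\theta_\infty>0$ along a subsequence. By (6) and (9),

$$\int_\Sigma\frac{2K\sqrt W}{\sqrt{KV_B^2+W^2}+W}\le4\pi .$$

Fatou's lemma gives $4\pi/\sqrt{\theta_\infty}\le4\pi$, so $\theta_\infty=1$. ∎

### B. Compactness

Weyl's estimate bounds $h$ in terms of second derivatives of $\det B$. Its versions in curved space, such as [14], assume control of the ambient metric. Here $\det B$ contains the unknown $p$, so neither is available. We show instead that the bulk equations give the dangerous term a favorable sign after integration.

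**Statement 3.** *If $T$ is bounded above, then $h\le C$.*

*Proof.* All bulk quantities in this proof refer to $\tilde g$. By Statement 1, $|\nabla U|\le C$ on $\{U\ge-3\}$. By (4), the curvature is bounded there. Also, $c\le F\le C$ and $h\ge c$.

*Step 1: the bulk inequality.* Let $S=\nabla^2U$. A cutoff function $\eta(U)$ has bounded Laplacian. Multiply

$$\tfrac12\Delta|\nabla U|^2=|S|^2+2|\nabla U|^4$$

by such a cutoff and integrate. The boundary term is $-\int_\Sigma p^2h\le0$, and $\int_{U\ge-3}|\nabla U|^2=3\int_\Sigma p$. Hence $\int_{U\ge-2}|S|^2\le C$.

Commuting derivatives and using (4) gives $|\Delta S|\le C|S|$. Integrating $\tfrac12\Delta|S|^2$ against a second cutoff, we find

$$\int_{U\ge-1}|\nabla S|^2\le C+\int_\Sigma\langle S,\nabla_\nu S\rangle .$$

On $\Sigma$ we have $S_{ab}=pB_{ab}$, $S_{a\nu}=p_{,a}$ and $S_{\nu\nu}=-ph$. The tensor $\nabla S$ is totally symmetric up to bounded terms, and $S$ is trace-free. Up to bounded terms, therefore,

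$$\begin{aligned}
\nabla_\nu S_{ab}&=p_{;ab}-p(B^2)_{ab}-phB_{ab},\\
\nabla_\nu S_{a\nu}&=-(ph)_{,a}-2B_a{}^bp_{,b},\\
\nabla_\nu S_{\nu\nu}&=-\Delta_\Sigma p+p|B|^2+ph^2 .
\end{aligned}$$

Contract with $S$ and integrate by parts, using $\mathrm{div}B=dh$. The terms without derivatives add up to $-p^2(\mathrm{tr}B^3+2h|B|^2+h^3)\le0$. The remaining terms give

$$\int_{U\ge-1}|\nabla S|^2+\int_\Sigma\left[2\nabla h\cdot\nabla p^2+5B(\nabla p,\nabla p)+3h|\nabla p|^2\right]\le C+C\int_\Sigma(h+|\nabla p|).\tag{12}$$

*Step 2: the wall inequality.* The tensor $B^c=h\gamma-B$ is divergence-free, and $B^c\ge(F/h)\gamma$. From (5) we have $\Delta B=\nabla^2h+K(2B-h\gamma)$. Applying $\Delta$ to $2F=h^2-|B|^2$ then gives Weyl's identity

$$B^c\cdot\nabla^2h=\Delta F+|\nabla B|^2-|\nabla h|^2+K(h^2-4F).\tag{13}$$

In an eigenframe of $B$, put $x=B_{11;1}$ and $y=B_{22;1}$, so that $F_{,1}=\lambda_2x+\lambda_1y$. By the Codazzi equation, $|\nabla B|^2-|\nabla h|^2$ equals $2(y^2-xy)$ plus the same expression with the indices interchanged. Now

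$$y^2-xy=\frac{hy^2-F_{,1}\,y}{\lambda_2}\ge-\frac{\lambda_1F_{,1}^2}{4hF}.$$

Hence $|\nabla B|^2-|\nabla h|^2\ge-B(\nabla F,\nabla F)/(2hF)$. Multiplying (13) by $h^q$, with $q\ge1$, and integrating, we obtain

$$\int_\Sigma\left[qh^{q-1}B^c(\nabla h,\nabla h)+Kh^q(h^2-4F)\right]\le\int_\Sigma h^{q-1}\left[q\nabla h\cdot\nabla F+\frac{B(\nabla F,\nabla F)}{2F}\right].\tag{14}$$

*Step 3: cancellation.* Take $q=1$. Since $\nabla F=2p\nabla p+\nabla K$ and $p^2\le F$,

$$\frac{B(\nabla F,\nabla F)}{2F}\le\tfrac52B(\nabla p,\nabla p)+Ch .$$

Moreover, $\int\nabla h\cdot\nabla K=-\int h\Delta K\le C\int h$. Add one half of (12) to (14). The terms $\nabla h\cdot\nabla p^2$ and $B(\nabla p,\nabla p)$ cancel. The remaining right-hand side is absorbed by $Kh^3$ and $h|\nabla p|^2$, so

$$\int_{U\ge-1}|\nabla S|^2+\int_\Sigma\left(\frac{|\nabla h|^2}{h}+h^3\right)\le C .\tag{15}$$

Thus $\sqrt h$ is bounded in $W^{1,2}(\Sigma)$, and $\|h\|_{L^{16}}\le C$.

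*Step 4: the pointwise bound.* Let $\Lambda=\max h$. By the Riccati equation, $\Sigma$ has no focal points within a distance $c/\Lambda$. The normal exponential map is also injective up to a distance of this order. Otherwise its first cut point would be the midpoint of a locally minimizing geodesic orthogonal to $\Sigma$ at both ends. The second variation excludes this, because $\mathrm{Ric}\ge0$ and $h>0$.

So there is a collar of width $c/\Lambda$ on which $\tilde g$ is uniformly equivalent to the product metric. Cut off $|S|$ across this collar and use the trace embedding $W^{1,2}\to L^4(\Sigma)$. By (15), $\|S\|_{L^4(\Sigma)}\le C\Lambda$, and therefore

$$\|\nabla F\|_{L^4}\le C\Lambda .\tag{16}$$

Since $h^2\ge4F$, Eq. (14) and Young's inequality give

$$\int|\nabla h^{q/2}|^2\le Cq^2\int h^q|\nabla F|^2\le Cq^2\Lambda^2\|h\|_{L^{2q}}^q .$$

The embedding $W^{1,2}(\Sigma)\subset L^8$ yields $\|h\|_{L^{4q}}\le(Cq^2\Lambda^2)^{1/q}\|h\|_{L^{2q}}$. Iterate over $q=8,16,32,\dots$, for which $\sum1/q=1/4$. The result is $\Lambda\le C\Lambda^{1/2}\|h\|_{L^{16}}$, so $\Lambda\le C$. ∎

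**Statement 4.** *Every sequence of solutions with bounded $T$ has a subsequence converging to a solution.*

*Proof. Near the wall.* We now have $c\gamma\le B\le C\gamma$, a collar of fixed width, and a bound for $\nabla F$ in $L^4$. In isothermal coordinates, eliminate $B_{22}$ from the Codazzi equations by means of $\det B=F$. This leaves a uniformly elliptic first-order system for $(B_{11},B_{12})$, with bounded coefficients and a source bounded in $L^4$. In two dimensions such a system gives a $W^{1,2+\epsilon}$ bound [15]. Its coefficients are then Hölder continuous, so $B$ is bounded in $W^{1,4}(\Sigma)$. By Schauder theory, a $C^{j,\alpha}$ bound for $p$, with $j\ge1$, gives the same bound for $B$.

The derivative of the curvature of $\tilde g$ is $O(|S|)$, and $S$ is bounded in $L^4$ on the collar by (15). Differentiating the Riccati equation along $\Sigma$ and applying Gronwall's lemma, we bound $\tilde g$ in $W^{1,4}$ in Gaussian coordinates.

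Since $4>3$, there are boundary harmonic coordinates on charts of fixed size. In them, the Ricci equation is elliptic, with Dirichlet data $\gamma$ for the tangential components and Neumann conditions determined by $h$ for the others. With bounded Ricci tensor and $h\in C^\alpha$, this bounds $\tilde g$ in $C^{1,\alpha}$ (see Sec. 2 of [16]). Schauder estimates then give

$$\tilde g\in C^{j,\alpha}\ \Rightarrow\ U\in C^{j+1,\alpha}\ \Rightarrow\ p,B\in C^{j,\alpha}\ \Rightarrow\ \tilde g\in C^{j+1,\alpha}.$$

As $c\le V_B\le C$, all derivatives of $\hat g$ are bounded on a fixed collar of $\partial X$.

*In the interior.* The mean curvature of $\partial X$ is $h-p\ge\sqrt K$. Since $\hat g$ is Ricci-flat, every point lies within $3/\sqrt{K_{\min}}$ of $\partial X$. Volume comparison along a chain of balls that starts in the collar shows that small balls outside the collar have volume at least $cr^4$. The Chern–Gauss–Bonnet formula bounds $\int_X|\mathrm{Riem}|^2$.

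Suppose that the curvature is unbounded. Rescale at points of maximal curvature, which by symmetry may be taken in $Y$. A subsequence converges to a complete, non-flat, Ricci-flat manifold with Euclidean volume growth and finite $L^2$ curvature. By [17], it is asymptotic to a cone $\mathbb R^4/\Gamma$, where $\Gamma$ is finite and acts freely on $S^3$.

Let $\sigma$ be the reflection $\tau\to-\tau$. Put $d(x)=\pm\frac12\mathrm{dist}(x,\sigma x)$, with opposite signs on the two halves of $X\setminus Y$. This function is 1-Lipschitz and odd under $\sigma$. Both $\sigma$ and $d$ pass to the limit and then to the cone. There $\sigma$ reverses orientation, so it is not the identity, and the zero set of $d$ is its fixed set.

Lift $d$ to $S^3$. The lift is $\Gamma$-invariant and takes both signs. Its zero set is a totally geodesic submanifold that separates $S^3$, so it consists of one great two-sphere and possibly isolated points. Hence $\Gamma$ preserves each hemisphere and fixes its pole. Thus $\Gamma$ is trivial, and the limit is flat by Bishop–Gromov rigidity. This is a contradiction.

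With curvature, volume and diameter controlled, Cheeger–Gromov compactness gives a smooth limit. The isometric $O(2)$ actions converge along a subsequence, and nearby actions of a compact group are conjugate [18]. The convergence may therefore be taken equivariant and, after an adjustment in the collar, with $\partial X$ fixed. The limit has $H>0$ by (6). ∎

### C. The round cavity

We shall deform $\gamma$ to a round metric. To count solutions, we need to know all of them at that end of the deformation. In this subsection the wall is the unit sphere, $\langle\cdot\rangle$ is the average over it, and $b=h/2$.

**Statement 5.** *For a round wall and given $\theta$, the only solution is Schwarzschild.*

*Proof.* We first show that $p$ is constant. Put $\bar p=\langle p\rangle$, $P=\langle p^2\rangle$ and $s=\sqrt{1+P}$. A Codazzi tensor on the unit sphere has the form $\nabla^2f+f\gamma$. Expanding $f$ in spherical harmonics gives Minkowski's inequality $\langle b\rangle^2\ge\langle\det B\rangle$, that is, $\langle b\rangle\ge s$.

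Suppose that $p$ is not constant, so that $\bar p^2<P$. Let $\mu=(s-1)/\bar p$. By (7), $s-\bar p\le\langle H\rangle/2<1$, so $0<\mu<1$. Clearly $\langle b-\mu p\rangle\ge1$.

Next, $p/\mu-b\le Q:=p/\mu-\sqrt{1+p^2}$. The triangle inequality gives $\langle p\sqrt{1+p^2}\rangle\ge\sqrt{\bar p^2+P^2}$, so

$$\mu\left(\langle Q^2\rangle-1\right)\le(\mu+\mu^{-1})P-2\sqrt{\bar p^2+P^2}.$$

The right-hand side has the sign of $G(\bar p^2)$, where

$$G(y)=\frac{(s-1)^2P^2}{y}+\left[(s+1)^2-4\right]y-2P^2 .$$

The function $G$ is convex, vanishes at $y=P$, and equals $-4(s-1)^2$ at $y=(s-1)^2$. Since $\bar p^2$ lies strictly between these points, $\langle Q^2\rangle<1$. After decreasing $\mu$ slightly, we have

$$\langle b-\mu p\rangle>1,\qquad\left\langle(p/\mu-b)_+^2\right\rangle<1,\tag{17}$$

where the subscript denotes the positive part.

Following Bunting and Masood-ul-Alam [19], give $Y$ the scalar-flat metric $(V_0+V)^4g$, where $V_0=V_B(1+\mu)/(1-\mu)$. Its boundary spheres $\Sigma_\pm$, on which $V=\pm V_B$, are round. With the normal directed towards increasing $V$, their mean curvatures are

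$$H_{\Sigma_+}=\frac{2(b-\mu p)}{(V_0+V_B)^2}>0,\qquad H_{\Sigma_-}=\frac{2(p/\mu-b)}{(V_0-V_B)^2}.$$

Shi and Tam [12] attach to $\Sigma_+$ a scalar-flat, asymptotically flat end with matching metric and mean curvature. Its mass is at most the Brown–York mass of $\Sigma_+$, which is negative by (17). The corner can be smoothed, keeping the scalar curvature nonnegative, with arbitrarily small changes of the mass and of the geometry near $\Sigma_-$ [20].

We obtain a manifold diffeomorphic to $\mathbb R^3$ minus a ball. It has negative mass and, by (17), $\int(H_{\Sigma_-})_+^2<16\pi$. The minimizing hull of $\Sigma_-$ has mean curvature $H_{\Sigma_-}\ge0$ almost everywhere on its contact set with $\Sigma_-$, and zero elsewhere. Its Hawking mass is therefore positive. But this Hawking mass is a lower bound for the total mass, by the theorem of Huisken and Ilmanen [21]. This contradiction shows that $p$ is constant.

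Hence $w$ is constant on $\Sigma$. Put $y=\sqrt{V_B^2+w^4}-w^2$, so that $V_B^2=y(y+2w^2)$. By (6), $HV_B\ge2y$. Then (9) gives $2wy\le V_B^2$, that is, $y\ge2w(1-w)$. Thus equality holds in (10), and the solution is Schwarzschild. Its horizon radius is $\sqrt\theta$. Isometries of the wall extend to the interior, so the solution is unique in the sense of Sec. II. ∎

An *infinitesimal deformation* is an invariant solution of the linearized Einstein equations on $X$ that preserves $\gamma$, $A_H$ and the constancy of $V$ on $\Sigma$. We call a solution *nondegenerate* if every such deformation equals $\mathcal L_Z\hat g$ for an invariant vector field $Z$ vanishing on $\partial X$.

**Statement 6.** *The Schwarzschild solution is nondegenerate for every $\theta$.*

*Proof.* Let $x=r_H$ and $v=\sqrt{1-x}$. On the wall, $w=x$, $V_B=2xv$, $H=2v$ and $b=(2-x)/(2v)$. Keep $a=1/(4x^2)$ fixed in $u=w+aV^2$, so that $u\equiv1$ in the background. A dot denotes the first variation.

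The right-hand side of (8) is of second order, so $L\dot u=0$. Also, $\dot u=0$ on the horizon. A harmonic component $f(r)$ of $\dot u$, of degree $\ell\ge1$, thus obeys

$$(1-x/r)(r^2f')'=\ell(\ell+1)f,\qquad f(x)=0 .$$

For $\ell=1$ the solution is $r-x$. By Sturm comparison, any nonzero $f$ has $f(1)\neq0$ and $f'(1)/f(1)\ge1/(1-x)$.

To first order, (6) is an equality, and its components with $\ell\ge1$ give $\dot H=-2\dot w/b$. Linearizing (11), we find

$$vf'(1)=\left(-v+\frac xb+2v\right)f(1),\qquad\text{so that}\qquad f'(1)=\frac{2+x}{2-x}f(1).$$

Since $(2+x)/(2-x)<1/(1-x)$, we conclude that $f=0$. So $\dot w$ is constant on $\Sigma$, and it vanishes by (3).

Inequality (9) is also an equality to first order. By (6), the ratio $H/V_B$ has negative derivative with respect to $V_B$ at fixed $w$. Hence $\dot V_B=0$, and then $\dot p=\dot H=0$. Now $\dot B$ is a trace-free Codazzi tensor on $S^2$, so it vanishes.

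Thus all linearized Cauchy data on $\partial X$ vanish. In Gaussian gauge, each harmonic component of the deformation solves a linear system of ordinary differential equations, regular for $r>x$, with zero initial data. The deformation therefore equals $\mathcal L_Z\hat g$ away from the horizon, with $Z=0$ on $\partial X$. The tensor $\nabla^2Z$ is a linear expression in $Z$ and $\nabla(\mathcal L_Z\hat g)$ with smooth coefficients. So all derivatives of $Z$ are bounded, and $Z$ extends smoothly across the horizon. ∎

### D. Existence and the two branches

**Statement 7.** *Part (a) of the Theorem holds.*

*Proof.* Write $\gamma=e^{2\omega}\gamma_0$, with $\gamma_0$ the unit round metric, and put $\gamma_t=e^{2t\omega}\gamma_0$. Its curvature satisfies

$$e^{2t\omega}K_t=1-t+te^{2\omega}K,$$

so $K_t>0$ for $t$ in a neighborhood of $[0,1]$. Let $\mathcal M$ be the set of solutions with parameters $(t,\theta)$. By Statements 2 and 4, the map $\mathcal M\to(t,\theta)$ is proper.

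*Step 1: an equivalent elliptic problem.* Fix a solution $\hat g_0$. For a nearby invariant metric $\hat g$ of class $C^{3,\alpha}$, let $\xi^i=\hat g^{jl}(\Gamma^i_{jl}-\Gamma^i_{0\,jl})$ be the DeTurck vector. Define $\phi$ on $\Sigma$ by $\mathrm{tr}_{\gamma_t}g=2e^{2\phi}$. For the unknowns $(\hat g,V_B)$, impose

$$\begin{gathered}
\mathrm{Ric}(\hat g)=\tfrac12\mathcal L_\xi\hat g\ \text{ in }X,\qquad A_H=\theta A_B(\gamma_t),\\
\xi=0,\quad V=V_B,\quad g|_\Sigma=e^{2\phi}\gamma_t,\quad e^{2\phi}(\det B-p^2)=K_t-\phi\ \text{ on }\Sigma .
\end{gathered}\tag{18}$$

These are Anderson's conditions [7], with the mean curvature replaced by the expression in the Gauss equation.

The Bianchi identity gives $\Delta\xi+\mathrm{Ric}(\xi)=0$. Since the Ricci tensor is small and $\xi=0$ on $\partial X$, we get $\xi=0$, and $\hat g$ is Ricci-flat. By the Gauss equation, the last condition in (18) then becomes $-\Delta_{\gamma_t}\phi+\phi=0$. So $\phi=0$, and $\hat g$ is a solution with wall metric $\gamma_t$.

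Conversely, the linearization of the gauge condition is the invertible Dirichlet Laplacian on vector fields. Every solution near $\hat g_0$ is therefore put in this gauge by a unique small equivariant diffeomorphism fixing $\partial X$. An isometry fixing $\partial X$ between two metrics near $\hat g_0$ is necessarily small, because the only such isometry of $\hat g_0$ is the identity. Thus (18) describes a neighborhood in $\mathcal M$, without repetitions. The same arguments, linearized, show that the linearization of (18) is injective exactly at nondegenerate solutions.

*Step 2: the index.* The interior operator is of Laplace type. Near $\partial X$ the circle acts freely, so it suffices to test the boundary conditions on $\tau$-independent decaying modes $e^{i\zeta\cdot x+|\zeta|n}$, where $n\le0$ is the normal coordinate. The Dirichlet conditions remove the $\tau\tau$ component and the trace-free tangential component. Write the others as $\dot g_{ab}=\chi\gamma_{ab}$, $\dot g_{an}=y_a$ and $\dot g_{nn}=z$. The remaining conditions have principal parts

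$$\partial_ny_a=\tfrac\epsilon2\partial_az,\qquad\partial_n\chi=\tfrac12\partial_nz+\epsilon\,\partial^ay_a,\qquad\tfrac h2\partial_n\chi=\epsilon\,(B^c)^{ab}\partial_ay_b,$$

with $\epsilon=1$. For any $\epsilon\in[0,1]$, elimination of $y$ and $\chi$ gives

$$\left[(1-\epsilon^2)h|\zeta|^2+2\epsilon^2B^c(\zeta,\zeta)\right]z=0 .$$

Since $B^c>0$, all components vanish. The problem is therefore elliptic throughout this homotopy. Couplings to the Dirichlet components can be scaled to zero without affecting this test. At $\epsilon=0$ we have a mixed Dirichlet–Neumann problem, whose index on invariant tensors is zero. The extra unknown $V_B$ balances the equation for $A_H$.

So (18) is a real-analytic Fredholm problem of index zero, and its solutions are smooth. By Lyapunov–Schmidt reduction, $\mathcal M$ is locally the zero set of an analytic map $f(t,\theta,y)\in\mathbb R^j$, with $y\in\mathbb R^j$. A solution is nondegenerate exactly when $\det\partial_yf\ne0$.

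*Step 3: parity.* We use analyticity in the manner of Dancer [22]. Restrict $(t,\theta)$ to an analytic path with parameter $s$, and let $n(s)$ be the number of nondegenerate solutions. We claim that, outside a discrete set of $s$, this number is finite and has constant parity.

Near a solution $z_0$ lying over $s_0$, complexify $f$. Consider the irreducible components of the germ $\{f=0\}$ on which $\det\partial_yf$ does not vanish identically. By the implicit function theorem, they are curves on which $s$ is not constant. For $s\ne s_0$ close to $s_0$, their points over $s$ are exactly the nondegenerate complex zeros near $z_0$. The number of these points is independent of $s$, and they tend to $z_0$ as $s\to s_0$. The nonreal ones occur in conjugate pairs. Hence the number of real ones has the same parity on both sides of $s_0$.

Cover the compact fiber over $s_0$ by finitely many such neighborhoods. Curves belonging to different centers are disjoint for $s$ close to $s_0$. This proves the claim. The proof applies equally to any open and closed part of the solution set.

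For a path starting at $t=0$, Statements 5 and 6 and properness give $n(s)=1$ near the start. So $n(s)$ is odd for all but finitely many $s$.

*Step 4: connectedness.* Let $J=\{1\}\times[\theta_1,\theta_2]$. Suppose that no connected set of solutions over $J$ meets the fibers over both endpoints. By Whyburn's separation lemma, the compact set of solutions over $J$ then splits into two disjoint compact parts, possibly empty. The first misses the fiber over $\theta_2$, and the second misses the fiber over $\theta_1$. By properness, this splitting extends over a neighborhood $O$ of $J$.

Choose a polynomial path that starts at $(0,\theta_1)$, passes close to $(1,\theta_1)$, and then stays in $O$ until it ends close to $(1,\theta_2)$. Consider the number of nondegenerate solutions in the first part, at generic points of this last stretch. It is odd near the beginning, where all solutions belong to the first part, and it is zero near the end. This contradicts Step 3. ∎

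**Statement 8.** *Parts (b) and (c) of the Theorem hold.*

*Proof.* Compactness is Statement 4. If $\theta(1-\theta)\to0$ along a sequence with bounded $T$, a limit solution would violate $0<\theta<1$. The converse is Statement 2. Solutions exist by Statement 7, so $T_m$ is attained, and Statement 1 bounds it. This proves (b).

Let $T_*(\theta)$ be the largest temperature among the solutions with given $\theta$, which form a nonempty compact set. Put $T_1=\inf_\theta T_*(\theta)$. For a round wall this is York's value, by Statement 5.

Given $T>T_1$, choose $\theta_0$ with $T_*(\theta_0)<T$. By (b), there are $\theta_1<\theta_0<\theta_2$ such that all solutions at $\theta_1$ and $\theta_2$ are hotter than $T$. The connected sets of Statement 7 over $[\theta_1,\theta_0]$ and $[\theta_0,\theta_2]$ therefore each contain a solution of temperature $T$. One has $\theta<\theta_0$, and the other has $\theta>\theta_0$. Keeping $\theta_0$ fixed as $T\to\infty$, Statement 2 shows that $\theta\to0$ for the first and $\theta\to1$ for the second.

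The Euclidean action, normalized to vanish for hot flat space, is

$$I=\frac\beta{8\pi}\int_\Sigma(H_0-H-p)=\beta E-\frac{A_H}4 .$$

By (6) and (7), $0<E<\frac1{8\pi}\int H_0$. Hence $I\to0$ for the small black hole and $I\to-A_B/4$ for the large one. ∎

## IV. CONCLUSIONS

We have shown that the family of black holes presupposed in [2] exists in every cavity of positive Gauss curvature. It realizes all horizon areas below the area of the wall and supplies two solutions at every sufficiently high temperature. As $T\to\infty$, the free energy $TI$ of the large solution is asymptotic to $-TA_B/4$, so it eventually lies below those of the small solution and of hot flat space. The minimum temperature has an explicit lower bound, which York's solution saturates.

Some hypothesis on the wall is necessary. A flat toroidal wall is filled by Rindler space times a torus at every temperature, always with $A_H=A_B$.

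We have not proved that there are exactly two solutions, that $T_1=T_m$ for a non-round wall, or that the heat capacity is positive along the whole large branch. Our threshold $T_1$ is also not explicit away from the round case. These questions, and the case of walls whose curvature changes sign, are left for further work.

## References

[1] J. W. York, Jr., Phys. Rev. D **33**, 2092 (1986).

[2] O. B. Zaslavskii, *Distorted vacuum black holes in the canonical ensemble*, arXiv:1805.03440.

[3] W. Israel, Phys. Rev. **164**, 1776 (1967).

[4] R. Geroch and J. B. Hartle, J. Math. Phys. **23**, 680 (1982).

[5] M. M. Akbar and G. W. Gibbons, arXiv:hep-th/0301026.

[6] D. Marolf and J. E. Santos, arXiv:2202.11786.

[7] M. T. Anderson, Geom. Topol. **12**, 2009 (2008).

[8] E. Witten, *A note on boundary conditions in Euclidean gravity*, arXiv:1805.11559.

[9] M. T. Anderson and M. A. Khuri, arXiv:0909.4550; M. T. Anderson, arXiv:1305.1540 and arXiv:1507.05887.

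[10] Z. An and L.-H. Huang, arXiv:2103.15887.

[11] L. Nirenberg, Commun. Pure Appl. Math. **6**, 337 (1953).

[12] Y. Shi and L.-F. Tam, J. Differential Geom. **62**, 79 (2002).

[13] D. C. Robinson, Gen. Relativ. Gravit. **8**, 695 (1977). For related maximum principles and monotonicity formulas, see V. Agostiniani and L. Mazzieri, Commun. Math. Phys. **355**, 261 (2017).

[14] S. Lu, *On Weyl's embedding problem in Riemannian manifolds*, arXiv:1608.07539.

[15] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane* (Princeton University Press, 2009).

[16] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas and M. Taylor, Invent. Math. **158**, 261 (2004).

[17] S. Bando, A. Kasue and H. Nakajima, Invent. Math. **97**, 313 (1989).

[18] K. Grove and H. Karcher, Math. Z. **132**, 11 (1973).

[19] G. L. Bunting and A. K. M. Masood-ul-Alam, Gen. Relativ. Gravit. **19**, 147 (1987).

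[20] P. Miao, Adv. Theor. Math. Phys. **6**, 1163 (2002).

[21] G. Huisken and T. Ilmanen, J. Differential Geom. **59**, 353 (2001). For the form used here, see Secs. 3 and 4 of H. Bray and P. Miao, arXiv:0707.3337.

[22] E. N. Dancer, Proc. London Math. Soc. **27**, 747 (1973).
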